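\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\bar\theta}
\newcommand{\one}{\mathbf 1}

\title{Causal transport and the sharp form of the\\ Ben-Or--Linial conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Informally, an adaptive attack on a collective coin-flipping protocol is a causal transport of the honest randomness, whose cost is the number of corrupted parties. Ben-Or and Linial conjectured that no protocol resists such attacks better than a majority vote, and Haitner and Karidi-Heller proved this up to polylogarithmic factors. By dynamic programming over conditional laws, reminiscent of causal transport, we show that majority is asymptotically optimal, constant included. For every $1\le k=o(n)$, with any number of rounds and any message length, the best $n$-party protocol lets $k$ corruptions produce one of the outcomes with probability $\Phi((1+o(1))k/\sqrt n)$. This follows from a Gaussian isoperimetric inequality for two opposing adversaries, in which threshold votes are extremal. We also obtain a non-asymptotic concentration inequality with the best constant in the exponent, and an exact infimum-convolution inequality.
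\end{abstract}

\section{Introduction}

This article concerns collective coin flipping in the full-information model of Ben-Or and Linial \cite{BL}. Here $n$ parties broadcast messages in turn, and the transcript determines a common bit. An \emph{adaptive} adversary follows the conversation and may at any moment corrupt a party, whose later messages it then chooses. The simplest protocol is a majority vote on $n$ fair bits. In it, $k$ corruptions give either outcome a probability close to $\Phi(k/\sqrt n)$, where $\Phi$ is the standard normal distribution function. Ben-Or and Linial conjectured that majority is optimal against adaptive adversaries, and in particular that no protocol tolerates more than $O(\sqrt n)$ corruptions; see \cite{GKP} for this formulation.

Lichtenstein, Linial and Saks \cite{LLS} proved the conjecture when each party sends a single fair bit. For one message of arbitrary length per party, it was obtained up to polylogarithmic factors by Goldwasser, Kalai and Park \cite{GKP} in the symmetric case, and by Kalai, Komargodski and Raz \cite{KKR} in general. In the same class and for $k=1$, Khorasgani, Maji and Wang \cite{KMW} showed that threshold votes are optimal within a factor two. The closest work to ours is that of Haitner and Karidi-Heller \cite{HK}, who treat parties that speak many times. They force some outcome of any protocol with $\sqrt n\,\mathrm{polylog}(n)$ corruptions and error $1/\log\log n$, and they ask whether the error can be made $2^{-\mathrm{polylog}(n)}$. Stronger adversaries, who see a message before deciding to replace it, are studied in \cite{GKP,EMM}, and the attacks of \cite{EMM} are connected with the Knothe--Rosenblatt transport in \cite{BEMN}. A recent application of many-round forcing to Byzantine agreement is \cite{Efron}.

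Our approach resembles the dynamic programming principle for causal transport of Backhoff, Beiglb\"ock, Lin and Zalashko \cite{BBLZ}. Its state consists of the observed path together with the \emph{conditional law} of the unobserved variable, and recursions of this kind reduce transport inequalities to a single step. For us the observed path is the transcript and the unobserved variable is the set of corrupted parties. The difficulty is that the cost is not additive in time: a party is paid for once and may speak arbitrarily often. We deal with this by running the recursions of two opposing adversaries together, and restricting their conditional laws to product measures that charge \emph{disjoint} sets of parties. Each party is then described by one signed number, and only the number of the current speaker has to be updated.

In Theorem \ref{thm:main} we determine in this way the asymptotic trade-off between an adversary with $k$ corruptions who wants the outcome $1$ and an adversary with $\ell$ corruptions who wants $0$. Corollary \ref{cor:maj} deduces that majority is optimal, including the constant, for every sublinear budget. Theorem \ref{thm:conc} is a bound valid for all $n,k,\ell$, which answers the question of \cite{HK}. Theorem \ref{thm:tau} is a causal counterpart of Maurey's infimum-convolution inequality \cite{Maurey}.

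Several auxiliary ideas come from elsewhere. Pairing the value functions of two opposing cheaters is the basis of Kitaev's bound for quantum coin flipping (see \cite{ABDR}). Corrupting parties at random and biasing their messages gently is the method of \cite{HK}, and attacking a large jump of the Doob martingale goes back to Cleve and Impagliazzo \cite{CI}. Our use of the Gaussian isoperimetric profile along a martingale follows Bobkov \cite{Bobkov} and Barthe--Maurey \cite{BM}.

Section \ref{sec:main} contains the model and the statements. The recursion and its main consequence are in Section \ref{sec:dpp}. Sections \ref{sec:large}, \ref{sec:crit} and \ref{sec:small} treat budgets much larger than, comparable to, and much smaller than $\sqrt n$; Theorems \ref{thm:conc} and \ref{thm:tau} are proved in the first of these. Section \ref{sec:opt} assembles the proof of Theorem \ref{thm:main}, and Section \ref{sec:ex} gives two counterexamples.

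\medskip
\textbf{Notation:} We write $[n]=\{1,\dots,n\}$ and $x^\pm=\max(\pm x,0)$. Further $\varphi=\Phi'$, $\Phi^{-1}(1)=+\infty$, and $I=\varphi\circ\Phi^{-1}$ is the Gaussian isoperimetric profile, so that $I(0)=I(1)=0$ and $II''=-1$ on $(0,1)$. Logarithms are natural.

\section{Main results}\label{sec:main}

An $n$-party \emph{protocol} is a finite tree with root $o$, whose nodes are the partial transcripts. Each inner node $v$ carries a speaker $i(v)\in[n]$ and a probability $\mu^v$ of full support on its children. Each leaf $z$ carries an outcome $f(z)\in\{0,1\}$. The kernels $\mu^v$ determine the law $\mu$ of an honest execution, and we put $p=\mu(f=1)$. There is no bound on the depth, on the degrees, or on how often a party speaks. Private coins are covered as well, since the conditional law of the next honest message depends only on the transcript.

\begin{definition}
An \emph{adversary} maintains a set $S\subset[n]$, initially empty. At each inner node $v$ it may first enlarge $S$. Then, if $i(v)\in S$, it selects the next node among the children of $v$; otherwise the next node is drawn from $\mu^v$. Its decisions may depend on the past and on independent randomness. We denote by $s_b(k)$ the largest probability of the outcome $b$ among adversaries that always keep $|S|\le k$, and set $\eps_b(k)=1-s_b(k)$.
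\end{definition}

If the honest draws are generated from independent uniform variables, then the $t$-th message under attack is a function of the first $t$ of them and of the adversary's coins. An attack is thus a causal transport plan in the sense of \cite{BBLZ}.

In a \emph{threshold protocol} with parameters $q$ and $m$, the parties announce in turn independent bits of mean $q$, and $f=1$ if the sum is at least $m$. \emph{Majority} is the case $q=1/2$, $m=(n+1)/2$ with $n$ odd; for even $n$ one party is ignored.

\begin{theorem}\label{thm:main}
Let $k=k(n)$ and $\ell=\ell(n)$ be positive integers such that $k=o(n)$ and $k/\ell$ is bounded away from $0$ and $\infty$. For every sequence of $n$-party protocols for which $p$ stays in a compact subset of $(0,1)$,
\begin{equation}\label{eq:main}
\Phi^{-1}\big(s_1(k)\big)+\Phi^{-1}\big(s_0(\ell)\big)\ \ge\ (2-o(1))\sqrt{\frac{k\ell}{n}} .
\end{equation}
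If these are threshold protocols with $q=k/(k+\ell)$, the left-hand side equals $(2+o(1))\sqrt{k\ell/n}$.
\end{theorem}

Let $V(n,k)$ be the infimum of $\max\{s_0(k),s_1(k)\}$ over all $n$-party protocols.

\begin{corollary}\label{cor:maj}
If $1\le k=o(n)$, then
\[
V(n,k)=\Phi\Big((1+o(1))\frac{k}{\sqrt n}\Big),
\]
and majority attains this asymptotic value.
\end{corollary}

The next two results hold for every $n$.

\begin{theorem}\label{thm:conc}
For every $n$-party protocol and all integers $k,\ell\ge0$,
\[
\eps_1(k)\,\eps_0(\ell)\ \le\ 4\exp\Big(-\frac{(k+1)(\ell+1)}{n}\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:tau}
For every $n$-party protocol, every positive function $g$ of the leaf and all $a,b>1$,
\[
\inf\E\big[a^{|S|}g\big]\ \cdot\ \inf\E\big[b^{|S|}/g\big]\ \le\ \Big(\frac{ab}{a+b-1}\Big)^{n}.
\]
Here each infimum runs over all adversaries and $S$ is the final corrupted set. For all $n,a,b$, equality holds for some protocol and some $g$.
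\end{theorem}

\begin{remark} We comment on the scope of these statements.
\begin{enumerate}
\item For $k=o(\sqrt n)$, including $k=1$, the least possible bias is $V(n,k)-\frac12\sim k/\sqrt{2\pi n}$. For $k\sim t\sqrt n$ we get $V(n,k)\to\Phi(t)$. For $\sqrt n\ll k\ll n$ we get $\log(1-V(n,k))\sim-k^2/2n$.
\item By Theorem \ref{thm:conc}, at most $\sqrt{2n\log(2/\delta)}$ corruptions force some outcome with error at most $\delta$. The choice $\delta=2^{-\mathrm{polylog}(n)}$ answers the question of \cite{HK}. By the last part of Theorem \ref{thm:main} and its proof, the constant in the exponent cannot be improved.
\item The outcome to be forced cannot be prescribed (Example \ref{ex:and}). It is also essential that corruption precedes the message: otherwise majority is \emph{not} optimal (Example \ref{ex:strong}).
\item We do not determine the exact exponential rate of $1-V(n,k)$ when $k\sim xn$ with $0<x<1/2$. Theorem \ref{thm:conc} gives it up to a constant factor. Proposition \ref{prop:single} shows that majority has the optimal rate among protocols in which each party speaks at most once.
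\end{enumerate}
\end{remark}

\section{Dynamic programming principle}\label{sec:dpp}

Let $G(z,S)\ge0$ be a cost which depends on the leaf and on the final corrupted set, and is nondecreasing in $S$. Its \emph{value function} $u(v,S)$ is the least expected cost of an adversary who starts at $v$ with $S$ already corrupted. We have $u=G$ at the leaves, and by backward induction
\begin{equation}\label{eq:dpp}
u(v,S)=\min_{S'\supset S}\begin{cases}\sum_x\mu^v(x)\,u(x,S')&\text{if } i(v)\notin S',\\[2pt] \min_x u(x,S')&\text{if } i(v)\in S',\end{cases}
\end{equation}
where $x$ runs over the children of $v$. In particular $u(v,\cdot)$ is nondecreasing. Positive multiples of value functions are value functions.

We use \eqref{eq:dpp} in averaged form. Fix an inner node $v$ with speaker $i$, and nonnegative weights $m(S)$ on the subsets of $[n]\setminus\{i\}$. Put
\[
u_0(x)=\sum_S m(S)\,u(x,S),\qquad u_1(x)=\sum_S m(S)\,u(x,S\cup\{i\}),
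\]
and write $u_0,u_1$ for the same sums at $v$. Then
\begin{equation}\label{eq:avg}
u_0\le u_1,\qquad u_0\le\sum_x\mu^v(x)u_0(x),\qquad u_1\le u_1(x)\ \text{ for every child }x .
\end{equation}

For $c\in\R_+^n$ define
\[
u[v,c]=\sum_{S\subset[n]}u(v,S)\prod_{i\in S}c_i .
\]
Up to normalization, this is the value at $v$ when the parties are corrupted independently with odds $c_i$. Call $(c,c')\in\R^n_+\times\R_+^n$ \emph{disjoint} if $c_ic_i'=0$ for all $i$. For $\alpha\in(0,1)$ let
\[
\Lambda_\alpha(c,c')=\prod_{i\le n}\big(1+\alpha c_i+(1-\alpha)c_i'\big).
\]
The following invariant loses nothing from one step to the next, which is why the length of the protocol plays no role.

\begin{proposition}\label{prop:key}
Let $u,w$ be value functions, and let $\Lambda$ be a finite linear combination, with positive coefficients, of functions $\Lambda_\alpha$. Suppose that for $v=o$ there is a disjoint pair $(c,c')$ with
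\begin{equation}\label{eq:inv}
u[v,c]\ge\Lambda(c,c')\quad\text{and}\quad w[v,c']\ge\Lambda(c,c').
\end{equation}
Then \eqref{eq:inv} holds at some leaf $v$, for some disjoint pair.
\end{proposition}

\begin{proof}
Suppose that \eqref{eq:inv} holds at an inner node $v$ with speaker $i$. We find a child at which it holds, changing only $(c_i,c_i')$.

With the other coordinates frozen, $\Lambda=C(1+\alpha c_i+\beta c_i')$ for some $C,\alpha,\beta>0$ with $\alpha+\beta=1$. Use the notation of \eqref{eq:avg}, with weights $C^{-1}\prod_{j\in S}c_j$ for $u$ and $C^{-1}\prod_{j\in S}c'_j$ for $w$. Let $\mathcal G$ be the set of $(y,y')\in\R^2$ for which there are $t,t'\ge0$ with $tt'=0$ and
\begin{equation}\label{eq:G}
y+tu_1\ge1+\alpha t+\beta t',\qquad y'+t'w_1\ge1+\alpha t+\beta t'.
\end{equation}
By hypothesis $(u_0,w_0)\in\mathcal G$.

\medskip
\textit{STEP 1:} The numbers $P=(u_1-\alpha)/\alpha$ and $Q=(w_1-\beta)/\beta$ are positive, and $PQ\ge1$.

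By symmetry we may assume that $(u_0,w_0)$ satisfies \eqref{eq:G} with $t'=0$. As $u_0\le u_1$ and $w_0\le w_1$, we get $(1+t)u_1\ge1+\alpha t$ and $w_1\ge1+\alpha t$. These say that $u_1-\alpha\ge\beta/(1+t)$ and $w_1-\beta\ge\alpha(1+t)$.

\medskip
\textit{STEP 2:} The set $\mathcal G$ is the union of the half-planes
\[
\mathcal H_1=\{(y-1)+P(y'-1)\ge0\},\qquad \mathcal H_2=\{Q(y-1)+(y'-1)\ge0\}.
\]
Indeed, putting $r=\alpha t$ or $r=\beta t'$, we see that $(y,y')\in\mathcal G$ if and only if, for some $r\ge0$,
\[
\big[\,y-1\ge-Pr,\ \ y'-1\ge r\,\big]\qquad\text{or}\qquad\big[\,y-1\ge r,\ \ y'-1\ge-Qr\,\big].
\]
Hence $\mathcal G\subset\mathcal H_1\cup\mathcal H_2$. Conversely, let $(y,y')\in\mathcal H_1$. If $y'\ge1$, the first alternative holds with $r=y'-1$. If $y'<1$, the second holds with $r=y-1\ge P(1-y')$, because $PQ\ge1$. The case of $\mathcal H_2$ is symmetric.

\medskip
\textit{STEP 3:} The point $(u_0,w_0)$ lies in one of these half-planes, each of which is defined by an increasing affine function. By the middle inequality in \eqref{eq:avg}, some child $x$ has $(u_0(x),w_0(x))$ in the same half-plane, and so in $\mathcal G$. Take the corresponding $(t,t')$ as the new $(c_i,c_i')$. Since $u_1(x)\ge u_1$ and $w_1(x)\ge w_1$, \eqref{eq:G} gives \eqref{eq:inv} at $x$.
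\end{proof}

\section{Large budgets}\label{sec:large}

We prove a weighted form of Theorem \ref{thm:conc}. For $\theta\in(0,1)$ put $\bt=1-\theta$ and
\[
\psi(t)=\log\big(\theta e^{-\bt t}+\bt e^{\theta t}\big).
\]
Note that $\psi\ge0$, and that $\psi(t)=\theta\bt t^2/2+O(|t|^3)$ near $0$.

\begin{proposition}\label{prop:large}
For every $n$-party protocol, all integers $k,\ell\ge0$ and all $t,t'>0$,
\[
\eps_1(k)^\theta\,\eps_0(\ell)^{\bt}\le2\max\Big\{e^{\,n\psi(t)-\theta\bt(t+t')(\ell+1)},\ e^{\,n\psi(-t')-\theta\bt(t+t')(k+1)}\Big\}.
\]
\end{proposition}

\begin{proof}
Let $u$ and $w$ be the value functions of the costs $\one\{f=0\text{ or }|S|>k\}$ and $\one\{f=1\text{ or }|S|>\ell\}$. Exceeding the budget never lowers these costs, so $u(o,\emptyset)=\eps_1(k)=:\eps_1$ and $w(o,\emptyset)=\eps_0(\ell)=:\eps_0$. We may assume that both are positive.

\medskip
\textit{STEP 1:} Choice of $\Lambda$.

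Let $h=t+t'$. Choose $\alpha\in(0,1)$ and $\beta=1-\alpha$ so that $\alpha'=\alpha e^{\bt h}$ and $\beta'=\beta e^{-\theta h}$ also add up to one. Then
\[
\kappa:=(\alpha/\theta)^\theta(\beta/\bt)^{\bt}=(\alpha'/\theta)^\theta(\beta'/\bt)^{\bt}.
\]
For $y_1,y_2>0$, and $r$ defined by $e^r=\theta\beta y_2/(\bt\alpha y_1)$, direct substitution gives
\begin{equation}\label{eq:amgm}
\alpha y_1+\beta y_2=\kappa\, y_1^\theta y_2^{\bt}\,e^{\psi(r)},\qquad \alpha' y_1+\beta' y_2=\kappa\, y_1^\theta y_2^{\bt}\,e^{\psi(r-h)} .
\end{equation}
Set
\[
\Lambda=\tfrac12\kappa^{-n}\big(e^{-n\psi(t)}\Lambda_\alpha+e^{-n\psi(-t')}\Lambda_{\alpha'}\big).
\]

\textit{STEP 2:} The root.

Choose $y_1,y_2\ge1$, one of them equal to $1$, such that $r=t$. Let $c_i=y_1-1$ and $c_i'=y_2-1$ for all $i$. By \eqref{eq:amgm}, $\Lambda(c,c')=(y_1^\theta y_2^{\bt})^n=:\Lambda^*$. By monotonicity, $u[o,c]\ge\eps_1y_1^n$ and $w[o,c']\ge\eps_0y_2^n$. So Proposition \ref{prop:key} applies to $\Lambda^*u/(\eps_1y_1^n)$ and $\Lambda^*w/(\eps_0y_2^n)$. Taking the weighted geometric mean of the two resulting inequalities, we obtain a leaf $z$ and a new disjoint pair with
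\begin{equation}\label{eq:leaf}
\eps_1^\theta\eps_0^{\bt}\,\Lambda(c,c')\le u[z,c]^\theta\, w[z,c']^{\bt}.
\end{equation}

\textit{STEP 3:} The leaf.

Suppose $f(z)=0$, and put $\lambda=e^{\theta h}=\beta/\beta'$. Then $u[z,c]=\prod(1+c_i)$ and $w[z,c']\le\lambda^{-\ell-1}\prod(1+\lambda c_i')$. From \eqref{eq:amgm} and $\psi\ge0$,
\[
\kappa(1+c_i)^\theta\le1+\alpha c_i,\qquad \kappa(1+\lambda c_i')^{\bt}\le\alpha'+\beta'(1+\lambda c_i')=1+\beta c_i' .
\]
As the pair is disjoint, the right-hand side of \eqref{eq:leaf} is at most
\[
e^{-\theta\bt h(\ell+1)}\kappa^{-n}\Lambda_\alpha(c,c')\le2e^{\,n\psi(t)-\theta\bt h(\ell+1)}\Lambda(c,c').
\]

Suppose $f(z)=1$, and put $\lambda=e^{\bt h}=\alpha'/\alpha$. Now $u[z,c]\le\lambda^{-k-1}\prod(1+\lambda c_i)$ and $w[z,c']=\prod(1+c_i')$, while
\[
\kappa(1+\lambda c_i)^\theta\le1+\alpha'c_i,\qquad\kappa(1+c_i')^{\bt}\le1+\beta'c_i'.
\]
The same argument with $\Lambda_{\alpha'}$ bounds the right-hand side of \eqref{eq:leaf} by $2e^{\,n\psi(-t')-\theta\bt h(k+1)}\Lambda(c,c')$.
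\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Take $\theta=1/2$, so that $\psi(t)=\log\cosh(t/2)\le t^2/8$. With $t=2(\ell+1)/n$ and $t'=2(k+1)/n$, both exponents in Proposition \ref{prop:large} are at most $-(k+1)(\ell+1)/2n$. Squaring gives the claim.
\end{proof}

For fixed $\theta$, the same choice of $t,t'$ yields
\begin{equation}\label{eq:moderate}
\theta\log\eps_1(k)+\bt\log\eps_0(\ell)\le-(2\theta\bt-o(1))\,\frac{k\ell}{n}
\end{equation}
whenever $\sqrt n\ll k\ll n$ and $k/\ell$ is bounded away from $0$ and $\infty$.

\begin{proof}[Proof of Theorem \ref{thm:tau}]
Let $u,w$ be the value functions of $a^{|S|}g$ and $b^{|S|}/g$, and let $U,W$ be the two infima. Assume by symmetry that $a\ge b$, and put $\sigma=a+b$ and $\alpha=a/\sigma$. At the pair $c_i=0$, $c_i'=a/b-1$ we have $\Lambda_\alpha=(2\alpha)^n$. So by monotonicity
\[
\frac{u[o,c]\,w[o,c']}{\Lambda_\alpha(c,c')^2}\ge UW\Big(\frac{\sigma^2}{4ab}\Big)^n .
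\]
By Proposition \ref{prop:key}, applied to suitable multiples of $u$ and $w$, the same lower bound holds at some leaf and some disjoint pair. With $r_i=\alpha c_i+(1-\alpha)c_i'$, the quotient there equals $\prod(1+\sigma r_i)/(1+r_i)^2$. Writing $y=1/(1+r_i)$, each factor is $\sigma y-(\sigma-1)y^2\le\sigma^2/(4(\sigma-1))$. The inequality follows.

For equality, let the parties announce independent numbers $g_i\in\{1,\sigma-1\}$ of mean $a$, and let $g=\prod g_i$. Then $1/g_i=(\sigma-g_i)/(\sigma-1)$ has mean $b/(\sigma-1)$. Since $ag_i\ge a$ and $b/g_i\ge b/(\sigma-1)$, corruption is of no use to either adversary. Thus $U=a^n$ and $W=(b/(\sigma-1))^n$.
\end{proof}

\subsection{Digression on linear budgets}

If nobody speaks twice, the cost is additive in time and a direct recursion gives more.

\begin{proposition}\label{prop:single}
Suppose that each party speaks at most once along every path. Then $\eps_1(k)\eps_0(\ell)\le\delta_n(k+1,\ell+1)$, where for $K,L\ge1$
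\[
\delta_n(K,L)=\frac{(n+1-K)!\,(n+1-L)!}{(n+1)!\,(n+1-K-L)!}\quad\text{if }K+L\le n+1,\qquad\delta_n(K,L)=0\quad\text{otherwise}.
\]
\end{proposition}

\begin{proof}
Put $\eps_b(-1)=1$, and $\delta_n(K,L)=1$ if $KL=0$. The claim then holds trivially when $k=-1$ or $\ell=-1$, and also when the root is a leaf. We use induction on $n$. Let $K=k+1\ge1$ and $L=\ell+1\ge1$, and suppose $Z=\eps_1(k)\eps_0(\ell)>0$. Abbreviate
\[
\delta=\delta_{n-1}(K,L),\qquad\delta'=\delta_{n-1}(K,L-1),\qquad\delta''=\delta_{n-1}(K-1,L).
\]

A child $x$ of the root carries an $(n-1)$-party protocol, with errors $\eps_b^x$. Under $\mu^o$, the ratios $\xi=\eps_1^x(k)/\eps_1(k)$ and $\zeta=\eps^x_0(\ell)/\eps_0(\ell)$ have means at least one. Corrupting the first speaker shows that $\eps_1^x(k-1)\ge\eps_1(k)$ and $\eps_0^x(\ell-1)\ge\eps_0(\ell)$. The induction hypothesis therefore gives $Z\xi\le\delta'$, $Z\zeta\le\delta''$ and $Z\xi\zeta\le\delta$.

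If $K+L>n+1$, then $\delta'\delta''=0$, which is a contradiction. Otherwise we take the mean of $(\delta'-Z\xi)(\delta''-Z\zeta)\ge0$ and obtain
\[
Z\le\frac{\delta'\delta''}{\delta'+\delta''-\delta}=\delta_n(K,L).\qedhere
\]
\end{proof}

For $k=\ell\sim xn$ with $0<x<1/2$, Stirling's formula turns this into $\min_b\eps_b(k)\le e^{-nJ(x)+o(n)}$, where
\[
J(x)=\tfrac12(1-2x)\log(1-2x)-(1-x)\log(1-x).
\]
By \eqref{eq:thr} below and Cram\'er's theorem, $J(x)$ is exactly the rate of majority.

\section{Budgets of order $\sqrt n$}\label{sec:crit}

Here the level curves of the product $uw$ must be replaced by those of $\Phi^{-1}(u)+\Phi^{-1}(w)$. We keep the disjoint product laws of Section \ref{sec:dpp} and argue locally at an optimal pair of them.

\begin{proposition}\label{prop:crit}
Let $a,b>0$ and $u^*,w^*\in(0,1)$. Suppose that along a sequence $n\to\infty$ we have $k\sim a\sqrt n$, $\ell\sim b\sqrt n$, and $n$-party protocols with $\eps_1(k)\ge u^*$ and $\eps_0(\ell)\ge w^*$. Then
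\[
-\Phi^{-1}(u^*)-\Phi^{-1}(w^*)\ge2\sqrt{ab}.
\]
\end{proposition}

\begin{proof}
Suppose not. Then the left-hand side is smaller than $2\sqrt{a'b'}$ for some $0<a'<a$ and $0<b'<b$. Below $n$ is large, and all error terms are uniform in the protocol and the node.

\medskip
\textit{STEP 1:} A regularized Gaussian distance.

For $\gamma\in(0,1/2)$ let $\Psi(x)=\Phi(x)+\gamma^2x+\gamma$, a diffeomorphism of $\R$. For $y\in\R^2$ put
\[
R(y)=-\Psi^{-1}(y_1)-\Psi^{-1}(y_2),\qquad H(y)=\big(R(y)^+\big)^2.
\]
As $\gamma\to0$, we have $R(u^*,w^*)\to-\Phi^{-1}(u^*)-\Phi^{-1}(w^*)$ and $R(1,0)\ge1/\gamma-\Phi^{-1}(1-\gamma)\to\infty$. We may therefore fix $\gamma$ such that
\begin{equation}\label{eq:gamma}
H(u^*,w^*)\le4a'b',\qquad H(1,0)=H(0,1)>(a'+b')^2 .
\end{equation}

The function $H$ is nonincreasing in each variable. Since $\Psi(x)+\Psi(-x)=1+2\gamma$, we have $R>0$ on the compact set
\[
\mathcal K=\{y\in[0,1]^2:\ y_1+y_2\le1+\gamma\}.
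\]
Thus $H$ is smooth near $\mathcal K$. On $\mathcal K$, with $x_j=\Psi^{-1}(y_j)$, the quantities
\[
A=-\partial_1H=2R/\Psi'(x_1),\qquad B=-\partial_2H=2R/\Psi'(x_2)
\]
are bounded away from $0$ and $\infty$.

The function $g(x)=\Psi''(x)/\Psi'(x)=-x\varphi(x)/(\varphi(x)+\gamma^2)$ is odd. As $\varphi/(\varphi+\gamma^2)$ decreases with $|x|$, we have $-g'\le\vartheta:=\varphi(0)/(\varphi(0)+\gamma^2)<1$. The vector $\nu=(1/A,-1/B)$ is orthogonal to $\nabla R$, and $x_2=-x_1-R$. Hence on $\mathcal K$
\begin{equation}\label{eq:curv}
D^2H[\nu,\nu]=\frac{g(x_1)+g(x_2)}{2R}=\frac{g(x_1)-g(x_1+R)}{2R}\le\frac\vartheta2 .
\end{equation}

\textit{STEP 2:} Soft budgets.

Let
\[
\chi_1(j)=\min\{1,Cn^{-1/2}(j-a'\sqrt n)^+\},\qquad\chi_0(j)=\min\{1,Cn^{-1/2}(j-b'\sqrt n)^+\},
\]
with a constant $C$ so large that $\chi_1(k+1)=\chi_0(\ell+1)=1$. Let $u$ and $w$ be the value functions of $\max\{\one_{f=0},\chi_1(|S|)\}$ and $\max\{\one_{f=1},\chi_0(|S|)\}$. They take values in $[0,1]$, and $u(o,\emptyset)\ge u^*$, $w(o,\emptyset)\ge w^*$.

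An adversary who starts with $S\cup\{i\}$ can imitate one who starts with $S$, by letting $i$ act honestly for as long as necessary. So at every node
\begin{equation}\label{eq:lip}
0\le u(v,S\cup\{i\})-u(v,S)\le Cn^{-1/2},
\end{equation}
and likewise for $w$. Letting all parties act honestly shows that
\begin{equation}\label{eq:honest}
u(v,S)+w(v,T)\le1+\chi_1(|S|)+\chi_0(|T|).
\end{equation}

\textit{STEP 3:} Good nodes.

For $e\in[-1,1]^n$ let $S$ and $T$ be random sets which contain the parties $i$ independently, with probabilities $e_i^-$ and $e_i^+$ respectively. Define
\[
y(v,e)=\big(\E u(v,S),\,\E w(v,T)\big),\qquad D(e)=\sum_ie_i-(b'-a')\sqrt n,
\]
\[
\mathcal J(v,e)=H(y(v,e))+\sum_ie_i^2+n^{-1/2}D(e)^2 .
\]
Call $v$ \emph{good} if $\min_e\mathcal J(v,e)\le(a'+b')^2$. The root is good: take $e_i=(b'-a')/\sqrt n$ and use \eqref{eq:gamma} and monotonicity.

Suppose $\mathcal J(v,e)\le(a'+b')^2$. Then $\sum|e_i|\le(a'+b')\sqrt n$ and $D(e)=O(n^{1/4})$. It follows that
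\[
\E|S|\le a'\sqrt n+O(n^{1/4}),\qquad\E|T|\le b'\sqrt n+O(n^{1/4}).
\]
The variances of $|S|$ and $|T|$ are $O(\sqrt n)$, so $\E\chi_1(|S|)$ and $\E\chi_0(|T|)$ are $o(1)$. By \eqref{eq:honest}, $y(v,e)\in\mathcal K$. If $v$ were a leaf, $y(v,e)$ would be within $o(1)$ of $(1,0)$ or $(0,1)$, contrary to \eqref{eq:gamma}. Thus no leaf is good. We reach a contradiction by showing that each good inner node has a good child.

\medskip
\textit{STEP 4:} Optimality at a good inner node.

Let $v$ be such a node, $i$ its speaker, and $e$ a minimizer of $\mathcal J(v,\cdot)$. Write $r_0=e_i$, and let $e^r$ be $e$ with its $i$-th coordinate replaced by $r$. Use the notation of \eqref{eq:avg}, the weights being the laws of $S\setminus\{i\}$ and $T\setminus\{i\}$. Put $d=u_1-u_0$ and $d'=w_1-w_0$. By \eqref{eq:lip} both lie in $[0,Cn^{-1/2}]$, and
\[
y(v,e^r)=(u_0+r^-d,\ w_0+r^+d').
\]
From now on $A,B,\nu$ are evaluated at $y(v,e)$. By Taylor's formula, uniformly in $r\in[-1,1]$,
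\begin{equation}\label{eq:parent}
0\le\mathcal J(v,e^r)-\mathcal J(v,e)=h(r)+(1+o(1))(r-r_0)^2,
\end{equation}
where
\[
h(r)=2\big(r_0+n^{-1/2}D(e)\big)(r-r_0)-Ad\,(r^--r_0^-)-Bd'(r^+-r_0^+).
\]
Taking $r=0$ gives $0\le-r_0^2+o(1)$. So $r_0=o(1)$, and in particular $r_0$ is interior. By \eqref{eq:parent}, both one-sided directional derivatives of $h$ at $r_0$ are nonnegative. Since $h$ is concave they vanish, and therefore $h\le h(r_0)=0$ everywhere.

\medskip
\textit{STEP 5:} Passing to a child.

For a child $x$ put $X=u_0(x)-u_0$ and $Y=w_0(x)-w_0$. By \eqref{eq:lip} and \eqref{eq:avg},
\[
u_0(x)\ge u_1(x)-Cn^{-1/2}\ge u_0-Cn^{-1/2}.
\]
Thus $X\ge-Cn^{-1/2}$, and similarly for $Y$. Both have nonnegative mean under $\mu^v$, so we can choose $x$ with
\[
A(1-r_0^-)X+B(1-r_0^+)Y\ge0 .
\]
There is then a number $Z=O(n^{-1/2})$ with $A(1-r_0^-)X\ge Z$ and $B(1-r_0^+)Y\ge-Z$. Indeed, take $Z=0$ if $X,Y\ge0$, and otherwise choose $Z$ to give equality for the negative one.

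Let $r=r_0+Z/2$. Since $u_1(x)\ge u_1$ and $w_1(x)\ge w_1$, we have coordinatewise
\[
y(x,e^r)\ge y(v,e^r)+\zeta,\qquad \zeta=Z\Big(\frac{1-r^-}{A(1-r_0^-)},\ -\frac{1-r^+}{B(1-r_0^+)}\Big).
\]
Here $\zeta=Z\nu+O(Z^2)$. As $r_0=o(1)$,
\[
A\zeta_1+B\zeta_2=Z\Big(\frac{r^+-r_0^+}{1-r_0^+}-\frac{r^--r_0^-}{1-r_0^-}\Big)=\Big(\frac12+o(1)\Big)Z^2 .
\]
Moreover $y(v,e^r)-y(v,e)=o(|Z|)$. So Taylor's formula, \eqref{eq:curv} and the monotonicity of $H$ give
\[
H(y(x,e^r))-H(y(v,e^r))\le\Big(-\frac12+\frac\vartheta4+o(1)\Big)Z^2 .
\]
Adding the equality in \eqref{eq:parent} and using $h\le0$, we conclude that
\[
\mathcal J(x,e^r)-\mathcal J(v,e)\le\Big(\frac{\vartheta-1}{4}+o(1)\Big)Z^2\le0 .
\]
Hence $x$ is good.
\end{proof}

\section{Small budgets}\label{sec:small}

For bounded $k$, independent corruptions would exceed the budget too often. We therefore construct the two adversaries explicitly, again so that their conditional laws charge disjoint sets of parties.

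Add deterministic messages so that all leaves have the same depth $N$. In this section probabilities and expectations refer to $\mu$, unless an attack is mentioned. Let $\F_t$ be generated by the first $t$ messages, and let $i_t$ be the $t$-th speaker, which is $\F_{t-1}$-measurable. Put
\[
M_t=\mu(f=1\mid\F_t),\qquad\Delta_t=M_t-M_{t-1},\qquad\sigma_t^2=\E[\Delta_t^2\mid\F_{t-1}].
\]

\begin{lemma}\label{lem:tokens}
Let $k,\ell\ge1$ with $k+\ell=o(\sqrt n)$. Uniformly over all protocols and all predictable processes $\gamma_t\ge0$ with $\sum_t\gamma_t^2\sigma_t^2\le1$,
\[
s_1(k)+s_0(\ell)-1\ge2\sqrt{\frac{k\ell}n}\,\Big(\E\sum_t\gamma_t\sigma_t^2-o(1)\Big).
\]
\end{lemma}

\begin{proof}
By symmetry assume $k\ge\ell$. Fix $\eta\in(0,1)$ and let $\theta=2\sqrt{(1-\eta)k\ell/n}=o(1)$. For each party consider the martingale
\[
X^i_t=\frac{k-\ell}{n}+\theta\sum_{s\le t:\ i_s=i}\gamma_s\Delta_s .
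\]
As in Tanaka's formula, its positive and negative parts have the same compensator:
\[
a_t:=\E\big[(X_t^{i_t})^+\mid\F_{t-1}\big]-(X_{t-1}^{i_t})^+=\E\big[(X_t^{i_t})^-\mid\F_{t-1}\big]-(X_{t-1}^{i_t})^- .
\]
Note that $0\le a_t\le\theta\gamma_t\sigma_t\le\theta$. Let $A_t=\sum_{s\le t}a_s$, a predictable process.

\medskip
\textit{STEP 1:} We have $\mu(A_N>\ell)=o(1)$.

Let $\lambda=(k+\ell)/n$ and $F(x)=\big((\lambda-|x|)^+\big)^2/(2\lambda)$. The function $F$ is $1$-Lipschitz, and $|x|+F(x)$ has a $\lambda^{-1}$-Lipschitz derivative. So the increment at time $t$ of the nonnegative process $\sum_iF(X_t^i)$ has conditional mean at most $\theta^2\gamma_t^2\sigma_t^2/(2\lambda)-2a_t$. Its conditional variance is at most $\theta^2\gamma_t^2\sigma_t^2$. Summing over $t$, we obtain a random variable $\Xi$ with $\E\Xi^2\le\theta^2$ such that
\[
2A_N\le nF\Big(\frac{k-\ell}n\Big)+\frac{\theta^2}{2\lambda}+\Xi=\frac{2\ell^2+2(1-\eta)k\ell}{k+\ell}+\Xi\le(2-\eta)\ell+\Xi .
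\]
Chebyshev's inequality gives $\mu(A_N>\ell)\le\theta^2/\eta^2$.

\medskip
\textit{STEP 2:} The adversary for the outcome $1$.

It has $k$ tokens, governed by independent random variables $U_1,\dots,U_k$. For $j\le\ell$, the variable $U_j$ is uniform on $(j-1,j]$, and token $j$ is given to $i_t$ just before step $t$ if $A_{t-1}<U_j\le A_t$. For $j>\ell$, the variable $U_j$ is a uniformly chosen party, which receives token $j$ at the start. Tokens are never moved, and the corrupted parties are those that hold one. There are thus at most $k$ of them.

Put $m_t=\E[(X_t^{i_t})^+\mid\F_{t-1}]$ and $\rho_t=(X_t^{i_t})^+/m_t$, with $\rho_t=1$ if $m_t=0$. A corrupted speaker draws its message with density $\rho_t$ relative to the honest law. This gives $M$ the drift $b_t=\E[\rho_t\Delta_t\mid\F_{t-1}]$. We have $b_t\ge0$, because $\rho_t$ is a nondecreasing function of $\Delta_t$.

For a node of depth $t-1$, consider the probability under attack that it is reached and its speaker is corrupted when speaking. Let $\omega_t$ be this probability divided by the $\mu$-probability of the node. Then
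\begin{equation}\label{eq:gain}
s_1(k)-p\ge\E\sum_t\omega_tb_t .
\end{equation}

\textit{STEP 3:} With probability $1-o(1)$, we have $\omega_t\ge(1-\eta)m_t$ for all $t$.

Fix a transcript, and write $\langle\cdot\rangle$ for integration over the $U_j$ with their prior law. Let $W_t^j$ be the product of the $\rho_s$ over those $s\le t$ at which $i_s$ holds token $j$. Define
\[
\bar W_t^j=\langle W_t^j\rangle,\qquad c_t^{j,i}=\big\langle W^j_{t-1}\one\{i\text{ holds token }j\text{ at step }t\}\big\rangle,\qquad C_t^i=\sum_jc_t^{j,i}.
\]
The total weight of party $i$ starts from $(X_0^i)^+$. Just before step $t$, the weight of $i_t$ increases by $\min(A_t,\ell)-\min(A_{t-1},\ell)$, and the step then multiplies it by $\rho_t$. Since $m_t\rho_t=(X_t^{i_t})^+$, induction gives
\begin{equation}\label{eq:weights}
C_t^i\le(X_{t-1}^i)^++a_t\one\{i=i_t\},\qquad\text{with equality if }A_t\le\ell .
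\end{equation}
For $i=i_t$ the right-hand side is $m_t$.

The process $\sum_i(X_t^i)^2$ is a submartingale whose terminal mean is at most $(k-\ell)^2/n+\theta^2=o(1)$. By Doob's inequality, \eqref{eq:weights} and $a_t\le\theta$,
\begin{equation}\label{eq:collide}
\max_t\sum_i(C_t^i)^2\to0\quad\text{in probability}.
\end{equation}

Next, $\bar W^j$ is a martingale which starts at $1$ and has increments $c_t^{j,i_t}(\rho_t-1)$. Since $x\mapsto x^+$ is $1$-Lipschitz,
\[
(C_t^{i_t})^2\,\E[(\rho_t-1)^2\mid\F_{t-1}]\le\operatorname{Var}\big((X_t^{i_t})^+\mid\F_{t-1}\big)\le\theta^2\gamma_t^2\sigma_t^2.
\]
Hence the submartingales $\big(\sum_j(\bar W_t^j-1)\big)^2$ and $\sum_j(\bar W_t^j-1)^2$ have terminal means at most $\theta^2$, and their maxima tend to zero in probability. Using $|\log(1+x)-x|\le x^2$ for $|x|\le1/2$, we get
\begin{equation}\label{eq:norm}
\max_{t,j}|\bar W_t^j-1|\to0\quad\text{and}\quad\max_{t,j}\Big|\prod_{j'\ne j}\bar W_t^{j'}-1\Big|\to0\quad\text{in probability}.
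\end{equation}

To bound $\omega_t$ from below, we keep only those values of $(U_1,\dots,U_k)$ for which, at step $t$, the speaker holds a token and nobody holds two. For such values, the density of the first $t-1$ messages under attack is $\prod_jW^j_{t-1}$.

Suppose that all $\bar W^j_{t-1}\ge1/2$. Under the product law with density $\prod_jW_{t-1}^j/\bar W_{t-1}^j$, token $j'$ is held by party $i$ with probability at most $2c_t^{j',i}$. We sum over the token $j$ held by the speaker. A union bound excludes that another token is at $i_t$ or that two others share a party, and gives
\[
\omega_t\ge\sum_jc_t^{j,i_t}\Big(\prod_{j'\ne j}\bar W_{t-1}^{j'}\Big)\Big(1-2C_t^{i_t}-2\sum_i(C_t^i)^2\Big).
\]
Step 1 and \eqref{eq:weights}--\eqref{eq:norm} now prove the claim.

\medskip
\textit{STEP 4:} Adding the two gains.

The adversary for the outcome $0$ is defined in the same way from $-X^i$ and $-\Delta$. As $(X_0^i)^-=0$, it needs only the first $\ell$ tokens. Steps 2 and 3 apply to it unchanged. The drifts of both adversaries are nonnegative, and
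\[
\E\big[(X_t^{i_t})^+\Delta_t\mid\F_{t-1}\big]+\E\big[(X_t^{i_t})^-(-\Delta_t)\mid\F_{t-1}\big]=\E\big[X_t^{i_t}\Delta_t\mid\F_{t-1}\big]=\theta\gamma_t\sigma_t^2 .
\]
The first term here is $m_tb_t$, and the second is its counterpart. Put $\Gamma=\sum_t\gamma_t\sigma_t^2$. Adding \eqref{eq:gain} and its counterpart, we find an event $\Omega$ of probability $1-o(1)$ such that
\[
s_1(k)+s_0(\ell)-1\ge(1-\eta)\,\theta\,\E[\one_\Omega\Gamma].
\]
By Cauchy--Schwarz, $\E\Gamma^2\le\E\sum_t\sigma_t^2\le1$. Therefore $\E[\one_\Omega\Gamma]=\E\Gamma-o(1)$. As $\eta$ was arbitrary, the lemma follows.
\end{proof}

It remains to choose $\gamma$.

\begin{proposition}\label{prop:small}
Let $k,\ell\ge1$ with $k+\ell=o(\sqrt n)$. Uniformly over all $n$-party protocols,
\[
s_1(k)+s_0(\ell)-1\ge\big(2I(p)-o(1)\big)\sqrt{k\ell/n}.
\]
\end{proposition}

\begin{proof}
As $2I\le1$, we may assume that the left-hand side is at most $\sqrt{k\ell/n}=o(1)$. Fix $\eta\in(0,1/2)$ and let
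\[
\tilde I(x)=\frac{I(\eta+(1-2\eta)x)}{1-2\eta}.
\]
This function is smooth and positive on $[0,1]$. It satisfies $\tilde I\tilde I''=-1$ and $\tilde I(0)=\tilde I(1)$, and it tends to $I$ uniformly as $\eta\to0$. Let $0<\delta<\min\tilde I$ be a small constant depending only on $\eta$.

Let $\tau$ be the first time at which some possible next message changes $M$ by more than $\delta$, with $\tau=N$ if there is none. On $\{\tau<N\}$, one of the two adversaries gains $\delta$ by corrupting the next speaker, sending that message, and acting honestly afterwards. Hence
\[
\delta\,\mu(\tau<N)\le s_1(1)+s_0(1)-1=o(1).
\]

Put $r_0=1$, and for $t\le\tau$ let
\[
\gamma_t=r_{t-1}/\tilde I(M_{t-1}),\qquad r_t=\big(r_{t-1}^2-\gamma_t^2\sigma_t^2\big)^{1/2}.
\]
This is well defined because $\sigma_t\le\delta$. Let $\gamma_t=0$ for $t>\tau$. Then $\gamma$ is predictable and $\sum_t\gamma_t^2\sigma_t^2\le1$.

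For $t\le\tau$ we have $|\Delta_t|\le\delta$. With $y=\tilde I(M_{t-1})$, Taylor's formula gives
\[
\E\big[r_t\tilde I(M_t)\mid\F_{t-1}\big]=r_{t-1}\Big(1-\frac{\sigma_t^2}{y^2}\Big)^{1/2}\Big(y-\frac{\sigma_t^2}{2y}+O(\delta\sigma_t^2)\Big)\ge r_{t-1}y-(1+\eta)\gamma_t\sigma_t^2,
\]
provided $\delta$ is small enough. Summing up to $\tau$, and using $r_\tau\le1$ and $M_N\in\{0,1\}$, we get
\[
(1+\eta)\,\E\sum_t\gamma_t\sigma_t^2\ge\tilde I(p)-\E\tilde I(M_\tau)\ge\tilde I(p)-\tilde I(0)-o(1).
\]
Apply Lemma \ref{lem:tokens} and let $\eta\to0$.
\end{proof}

\section{Optimality of threshold protocols}\label{sec:opt}

We can now put the three ranges together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r=\sqrt{k\ell/n}$. Passing to subsequences, we may assume that $k/\ell$ converges, that $s_1=s_1(k)$ and $s_0=s_0(\ell)$ converge, and that $r$ converges in $[0,\infty]$. Since $s_1\ge p$ and $s_0\ge1-p$, both terms on the left of \eqref{eq:main} are bounded from below.

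\medskip
\textit{STEP 1:} The inequality.

If $r\to0$, write the left-hand side of \eqref{eq:main} as $\int_{1-s_0}^{s_1}dx/I(x)$. The interval of integration contains $p$. By Proposition \ref{prop:small} it has a subinterval of length $(2I(p)-o(1))r$ which contains $p$. On this subinterval $I=I(p)+o(1)$, and \eqref{eq:main} follows.

Suppose that $r$ has a positive finite limit. If $s_1\to1$ or $s_0\to1$, there is nothing to prove. Otherwise apply Proposition \ref{prop:crit}, with $u^*$ and $w^*$ increasing to the limits of $1-s_1$ and $1-s_0$.

Finally let $r\to\infty$, and suppose that \eqref{eq:main} fails. Along a subsequence we then have $\Phi^{-1}(s_1)\le xr$ and $\Phi^{-1}(s_0)\le yr$, for constants $x,y>0$ with $x+y<2$. Thus
\[
\log\eps_1(k)\ge-(1+o(1))\,x^2r^2/2,\qquad\log\eps_0(\ell)\ge-(1+o(1))\,y^2r^2/2 .
\]
Inserting this in \eqref{eq:moderate} with $\theta=y/(x+y)$ gives $xy/2\ge2xy/(x+y)^2$. This contradicts $x+y<2$.

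\medskip
\textit{STEP 2:} Threshold protocols.

Under any attack, the honest bits, in their order of appearance, can be read from one i.i.d.\ sequence. Let $B_j$ be its partial sums. If the adversary chooses $j$ of the bits, the total lies between $B_{n-j}$ and $B_{n-j}+j$. These intervals grow with $j$, and their endpoints are attained by corrupting fixed parties. Hence
\begin{equation}\label{eq:thr}
s_1(k)=\PP(B_{n-k}\ge m-k),\qquad s_0(\ell)=\PP(B_{n-\ell}<m).
\end{equation}
Our assumptions keep $q$ away from $0$ and $1$, and force $m=nq+O(\sqrt n)$. We claim that
\begin{equation}\label{eq:shift}
\Phi^{-1}(s_1)-\Phi^{-1}(p)\sim k\sqrt{\frac{1-q}{qn}},\qquad\Phi^{-1}(s_0)+\Phi^{-1}(p)\sim\ell\sqrt{\frac{q}{(1-q)n}} .
\end{equation}
For $r$ of order one this is the central limit theorem. For $r\to\infty$ it is the moderate deviation estimate for binomial tails. For $r\to0$ we sum the identities
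\[
s_1(j+1)-s_1(j)=(1-q)\,\PP(B_{n-j-1}=m-j-1),\qquad s_0(j+1)-s_0(j)=q\,\PP(B_{n-j-1}=m-1).
\]
By the de Moivre--Laplace local limit theorem, both point probabilities are $(I(p)+o(1))/\sqrt{nq(1-q)}$, uniformly for $j\le k+\ell$. This proves \eqref{eq:shift}. For $q=k/(k+\ell)$, both right-hand sides there equal $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maj}]
Majority has $p=q=1/2$, so \eqref{eq:shift} gives the upper bound. For the lower bound take any sequence of protocols, and pass to a subsequence along which $p$ converges and $k/\sqrt n$ converges in $[0,\infty]$. If $k/\sqrt n\to\infty$, Theorem \ref{thm:conc} gives $\min_b\eps_b(k)\le2e^{-k^2/2n}$, which suffices. If $k=O(\sqrt n)$ and $p$ tends to $0$ or $1$, then $\max_bs_b(k)\to1$. In the remaining case Theorem \ref{thm:main} applies with $\ell=k$.
\end{proof}

\section{Counterexamples}\label{sec:ex}

All our inequalities involve two adversaries. The first example, a variant of one in \cite{HK}, shows that this cannot be avoided.

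\begin{example}\label{ex:and}
Consider the threshold protocol with $q=2^{-1/n}$ and $m=n$, whose outcome is the conjunction of all bits. Here $p=1/2$ and $s_0(1)=1$, while $s_1(k)=2^{-1+k/n}\to1/2$ for $k=o(n)$. The law $\mu(\,\cdot\mid f=1)$ has relative entropy $\log2$ with respect to $\mu$, yet producing it takes $n$ corruptions. So a one-sided transport-information inequality of the kind proved in \cite{BBLZ}, with a constant of order $\sqrt n$, is false for our cost.
\end{example}

A \emph{strongly adaptive} adversary \cite{GKP} sees the message drawn by an honest speaker, and may then corrupt that speaker and replace the message. Our lower bounds apply to it a fortiori. The optimality of majority, however, does not carry over.

\begin{example}\label{ex:strong}
Let $k\sim t\sqrt n$ with $t>0$. Against majority, a strongly adaptive adversary reverses the first $k$ unfavourable votes and succeeds with probability $\Phi(2t)+o(1)$.

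Now let each party send two messages. The first is a fair sign $\varsigma$. The second is its score, equal to $2\varsigma$ with probability $2/3$ and to $-\varsigma$ otherwise. The outcome is $1$ if the total score is positive. An honest score has mean $0$ and variance $3$, and its conditional mean given the sign is $\varsigma$.

Draw all honest messages in advance. For a corrupted party, let $e$ be the conditional mean of its honest score, given those of its honest messages that the adversary has seen. Its actual score differs from $e$ by at most $3$. Indeed, before the second message is seen we have $|e|\le1$, and afterwards only the two values $2\varsigma$ and $-\varsigma$ are available. Given the adversary's view, the differences between the honest scores and these means are independent, centred and bounded. Their sum over the corrupted parties is thus $O(\sqrt k)$ in probability.

The attack therefore moves the total by at most $3k+o(\sqrt n)$ in probability. By the central limit theorem, either outcome has probability at most $\Phi(\sqrt3\,t)+o(1)$, and $\Phi(\sqrt3\,t)<\Phi(2t)$.
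\end{example}

\end{document}
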